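\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{ques}[prop]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Zl}{\mathbb Z_\ell}
\newcommand{\wh}{\widehat}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Reconstruction over non-closed fields]{Reconstructing function fields over non-closed fields from $\ell$-adic Milnor K-theory}
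\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be any field of characteristic zero or, more generally, any field of characteristic $\neq\ell$ that is not algebraic over a finite field. Let $F/k$ be a function field of transcendence degree $\geq 2$. We prove that the $\ell$-adic completion of $K^M_*(k)\to K^M_*(F)$ determines $F/k$ functorially, up to purely inseparable extensions. Thus the Bogomolov--Pop reconstruction theorem does not need an algebraically closed ground field. The main step is to recover the constant reductions of residual curves, which commuting pairs of characters do not detect directly.
\end{abstract}

\maketitle

\section{Introduction}

We study the following question.

\begin{ques}\label{Q}
Let $F/k$ be a function field over an arbitrary field. Does the morphism of Milnor rings $K^M_*(k)\to K^M_*(F)$ determine $F/k$? Does its $\ell$-adic completion already do so?
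\end{ques}

Cadoret and Pirutka raise the first question at the end of \cite[\S2]{CP}. The second is the one that matters in anabelian geometry, because it is the completion, and not the ring itself, that can be read from a pro-$\ell$ Galois group. For $k$ algebraically closed it is the Bogomolov--Pop conjecture, recently proved in \cite{O1}. We answer both questions positively, up to inseparability, in transcendence degree $\geq 2$ over every field that is not algebraic over a finite field. No arithmetic hypothesis is made on $k$.

\subsection{Main result}
Fix a prime $\ell$. A \emph{function field} $F/k$ is a finitely generated extension, of characteristic $p\neq \ell$, in which $k$ is algebraically closed. A field is \emph{locally finite} if it is algebraic over a finite field. Put
$$\wh K_n(F)=\varprojlim_m K^M_n(F)/\ell^m,\qquad \wh F=\wh K_1(F).$$
We write $\wh F$ additively and denote by $[x]$ the class of $x\in F^\times$. Since $F^\times/k^\times$ is free, $\wh k$ is a submodule of $\wh F$ with torsion-free quotient. These groups do not change when $F$ is replaced by its perfect closure $F^i$.

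\begin{defi}
An isomorphism of $\Zl$-modules $\phi:\wh{F'}\to\wh F$ is \emph{compatible} if $\phi(\wh{k'})=\wh k$ and if, for all $x,y\in\wh{F'}$,
$$\{x,y\}=0\ \text{ in }\wh K_2(F')\iff\{\phi x,\phi y\}=0\ \text{ in }\wh K_2(F).$$
\end{defi}

An isomorphism of Milnor rings, completed or not, which matches the constants in degree one gives such a $\phi$. Let $\Isom^c(\wh{F'},\wh F)$ be the set of compatible isomorphisms. Let $\overline{\Isom}(F'/k',F/k)$ be the set of field isomorphisms $F'^i\to F^i$ carrying $k'^i$ onto $k^i$, taken modulo powers of Frobenius when $p>0$.

\begin{theo}\label{Main}
Let $F/k$ and $F'/k'$ be function fields of transcendence degree $\geq2$, with $k$ and $k'$ not locally finite. Then the natural map
$$\overline{\Isom}(F'/k',F/k)\longrightarrow \Isom^c(\wh{F'},\wh F)/\Zl^\times$$
is a bijection.
\end{theo}

The ground fields, their characteristics and the transcendence degrees are not assumed to agree. If $\wh k$ and $\wh{k'}$ are torsion, for instance if $k,k'$ are real closed or solvably closed, the condition $\phi(\wh{k'})=\wh k$ is automatic. The theorem fails for curves over an algebraically closed field, for which $\wh K_2=0$.

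Write $\Gamma_E$ for the maximal pro-$\ell$ Galois group of a field $E$, and $\Gamma_E^c$ for its maximal abelian-by-central quotient.

\begin{coro}\label{Galois}
Let $F/k$ and $F'/k'$ be as in Theorem \ref{Main}. Then $F^i/k^i\simeq F'^i/k'^i$ in each of the following cases.
\begin{itemize}
\item[(i)] Both fields contain $\mu_\ell$, and the morphisms $\Gamma_F\to\Gamma_k$ and $\Gamma_{F'}\to\Gamma_{k'}$ are isomorphic, compatibly with the cyclotomic characters.
\item[(ii)] Both fields contain $\mu_{\ell^\infty}$, and the morphisms $\Gamma^c_F\to\Gamma^c_k$ and $\Gamma^c_{F'}\to\Gamma^c_{k'}$ are isomorphic.
\end{itemize}
\end{coro}

\subsection{Comparison with existing results}
Reconstruction from the uncompleted Milnor ring is due to Bogomolov and Tschinkel \cite{BT09} over algebraically closed fields of characteristic zero, and to Cadoret and Pirutka \cite{CP} over all algebraically closed fields and over finite fields. Topaz \cite{T22} treats $K^M_*\otimes\Q$ for arbitrary fields of absolute transcendence degree $\geq5$. These proofs start from the group $F^\times$ or $F^\times\otimes\Q$, which is not given inside $\wh F$.

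The $\ell$-adic problem was posed by Bogomolov \cite{Bog}. It was solved over $\overline{\mathbb F}_p$ by Bogomolov--Tschinkel \cite{BT08,BT11} and Pop \cite{P12}. The closest earlier work consists of two preprints of OpenAI, which solve it over all algebraically closed fields, $\ell$-adically \cite{O1} and modulo $\ell$ \cite{O2}. Over non-closed fields, the theorems of Pop \cite{P94}, Mochizuki \cite{Moc} and Topaz \cite{T19} concern finitely generated or sub-$p$-adic ground fields and use the action of the full absolute Galois group of the ground field.

Theorem \ref{Main} is not a formal consequence of the algebraically closed case, since $\phi$ does not come with an extension to $F\bar k$. Our proof does not rely on the theorems of \cite{O1,O2}, and it reproves that of \cite{O1} for $k\neq\overline{\mathbb F}_p$. We do not treat locally finite ground fields, nor coefficients modulo $\ell$.

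\subsection{Strategy of proof}
An element of $\wh F$ may have infinitely many zeros and poles. Bogomolov and Tschinkel \cite[\S6]{BT11} bound supports by applying the Hurwitz formula on curves of bounded genus, and \cite{O1} makes the bound uniform along a pencil by using five of its members. We borrow this argument in Subsection \ref{Bound}. It requires $\phi$ to control the genus of residual curves and the degrees of their closed points. Over an algebraically closed field the degrees are $1$ and the genus is read from the $\ell$-torsion of the Jacobian. Over a general field this torsion need not be rational, and the inertia group of a point says nothing about its degree.

Section \ref{Val} removes this obstacle. By Chebotarev's theorem, the torsion points and any given closed point become rational modulo a suitable place of the ground field. So it suffices to show that $\phi$ respects the reductions of a curve modulo such places. They add nothing to the inertia modulo constants, so the local theory does not detect them. We recover them as limits of valuations that it does detect (Proposition \ref{Curves}). The preliminary Lemmas \ref{Flags} and \ref{Reduced} adapt ideas of Pop on the density of inertia \cite{P10,P18}.

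In Section \ref{Proof} the bound on supports attaches a fibration of a model of $F$ over a curve to each nonconstant element of $F'$. The Steinberg relation shows that $\PGL_2(k')$ acts on a quotient of this curve. A rigidity lemma, proved in Section \ref{Rigid} and close in spirit to the field configurations of \cite{EH}, turns this action into a field embedding.

\section{Milnor K-rings and valuations}\label{Val}

We fix $F/k$, $F'/k'$ as in Theorem \ref{Main} and a compatible $\phi$. After purely inseparable extensions we may assume that $k$ and $k'$ are perfect. Everything in this section is symmetric in $F$ and $F'$.

\subsection{Recollection on commuting characters}
For a field $E$ let $G_E=\Hom(E^\times,\Zl)$, with the topology of pointwise convergence. For a valuation $v$ of $E$, with value group $vE$ and residue field $Ev$, let $I_v\subset D_v\subset G_E$ be the annihilators of the units and of $1+\m_v$. They are closed and saturated, and $D_v/I_v=G_{Ev}$ because $vE$ is torsion-free. A character or a submodule is \emph{valuative} if it lies in some $I_v$. Two characters $f,g$ \emph{commute} if
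$$f(x)g(1-x)=f(1-x)g(x)\qquad\text{for all }x\neq0,1.$$
Two elements of $D_v$ commute if and only if their images in $G_{Ev}$ do.

\begin{lemm}\label{Local}
\begin{itemize}
\item[(i)] If $I$ is valuative, there is a coarsest valuation $v_I$ with $I\subset I_{v_I}$. It is obtained from any $v$ with $I\subset I_v$ by dividing $vE$ by the largest convex subgroup killed by $I$. The centralizer of $I$ is $D_{v_I}$.
\item[(ii)] In a submodule of pairwise commuting characters, the valuative elements form a valuative submodule of corank $\leq1$.
\item[(iii)] A character $f$ that commutes with two non-commuting characters $g_1,g_2$ is valuative.
\end{itemize}
\end{lemm}

\begin{proof}
Parts (i) and (ii) are the fundamental results of the local theory, valid for all fields; see \cite{T17} and \cite[\S2]{T19}. For (iii), suppose that $f$ is not valuative. By (i) and (ii) there are valuations $v_j$ with $f\in D_{v_j}$ and $h_j=a_jg_j+b_jf\in I_{v_j}$, where $a_j\neq0$. If $v_1,v_2$ are comparable, then $h_1,h_2$ commute, hence so do $g_1,g_2$. If not, then $(1+\m_{v_1})(1+\m_{v_2})$ is the unit group of their finest common coarsening, by the approximation theorem, so $f$ is valuative.
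\end{proof}

Two characters commute exactly when the alternating form they define factors through $\wh K_2$. So the dual of $\phi$ preserves commutation in both directions, and we use it to identify $G_F$ and $G_{F'}$. A superscript $0$ denotes the characters that are trivial on $k^\times$, or equivalently on $k'^\times$.

\subsection{Some valuation-theoretic observations}
Let $d$ be the transcendence degree of $F/k$. For a valuation $v$ of $F$, not necessarily trivial on $k$, let $r(v)$ be the rational rank of $vF/vk$ and $\tau(v)$ the transcendence degree of $Fv/kv$. Then $r(v)+\tau(v)\leq d$, and $I_v^0$ has rank at most $r(v)$. If $r(v)+\tau(v)=d$ we call $v$ \emph{Abhyankar}. In that case $vF/vk$ and $Fv/kv$ are finitely generated \cite[VI, \S10.3]{Bou}, $I^0_v$ has rank $r(v)$, and all coarsenings of $v$ are Abhyankar.

An \emph{adapted basis} for such a $v$ consists of $r(v)$ elements $x_j$ whose values are independent over $vk$, and $\tau(v)$ units whose residues are algebraically independent over $kv$. Let $F_0$ be the field they generate over $k$, and put $N=[F:F_0]!$. Then $N\cdot vF\subset vF_0=vk\oplus\bigoplus_j\Z\, v(x_j)$. Hence:

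\smallskip
\noindent$(*)$ \emph{An element of $D_v^0$ is determined by its values on the $x_j$ and by its image in $G_{Fv}$, which is trivial on $(kv)^\times$. After multiplication by $N$, these data can be prescribed arbitrarily.}
\smallskip

Limits are taken along ultrafilters, to which ``almost all $i$'' refers. The valuation ring of $v=\lim v_i$ consists of the elements that are integral at almost all $v_i$. A limit of elements of $I_{v_i}$ lies in $I_v$, and a limit of elements of $D_{v_i}$ lies in $D_v$. We use two further facts.
\begin{itemize}
\item If $F/F_0$ is finite and valuations of $F_0$ converge to $v|_{F_0}$, they have extensions to $F$ that converge to $v$. Indeed, the ultrapower of $F$ is the tensor product over $F_0$ of $F$ and the ultrapower of $F_0$, so $v$ and the ultraproduct valuation have a common extension to it.
\item If $v=\lim v_i$ and these valuations share an adapted basis, then for $f\in I_v^0$ the character $Nf$ is the limit of the elements of $I^0_{v_i}$ that agree with it on the $x_j$. Indeed, every $N$-th power is the product of a constant, a monomial in the $x_j$ and a $v$-unit, and the latter is a unit at almost all $v_i$.
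\end{itemize}

A \emph{flag} is a valuation $v$ with $r(v)=d$, and $I_v^0$ is its \emph{flag group}. A \emph{curve valuation} is a valuation $w$ with $r(w)=d-1$ and $\tau(w)=1$. We denote by $C_w$ the smooth projective curve with function field $Fw$, viewed over its field of constants $k_w$, a finite extension of $kw$. Composing $w$ with the valuation $\ord_P$ at a closed point $P\in C_w$ gives a flag $w_P$, which we call a \emph{point} of $w$.

Call an Abhyankar valuation $v$ \emph{reduced} if $v=v_{I^0_v}$, that is, if no nonzero convex subgroup of $vF$ lies in $vk\otimes\Q$. Points are reduced. So the flag group of $w_P$ determines $w_P$, and hence $w$. For $P\neq Q$ we have $I_w^0=I^0_{w_P}\cap I^0_{w_Q}$.

Two inequivalent discrete valuations of a field do not commute, as one sees by taking $x$ and $1-x$ to be uniformizers for them. So $D_v$ is not commutative if $v$ is Abhyankar with $\tau(v)>0$. For a curve valuation $w$, the centre of $D_w$ is $I_w$. Indeed, by Lemma \ref{Local} a nonzero central element of $G_{Fw}$ would give a nontrivial valuation $u$ of $Fw$ with $D_u=G_{Fw}$. But by approximation $1+\m_u$ contains a uniformizer at some closed point.

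Finally, for a smooth projective curve $C$ let $H_C$ be the group of characters of its function field that are trivial on the constants. Let $A_C\subset H_C$ be the closed submodule generated by the $\ord_P$. Dualizing the inclusion of principal divisors in divisors gives
\begin{equation}\label{Pic}
H_C/(A_C+\ell H_C)=\Hom(\Pic(C)[\ell],\mathbb F_\ell).
\end{equation}
In particular $H_C/A_C$ is finitely generated.

\subsection{Detecting flags}

\begin{lemm}\label{Flags}
The extensions $F/k$ and $F'/k'$ have the same transcendence degree and the same flag groups.
\end{lemm}

\begin{proof}
Let $v$ be a flag of $F$ and $0\neq f\in I_v^0$. We claim that $f$ is valuative for $F'$. Replace $v$ by the coarsest valuation with $f\in I_v$. If now $\tau(v)>0$, the claim follows from Lemma \ref{Local}(iii).

Otherwise $v$ is still a flag. View $f$ as a linear map from $\Gamma=vF\otimes\Q$ to $\Q_\ell$. It kills $\Gamma_k=vk\otimes\Q$ but no nonzero convex subgroup. The images of the nonzero convex subgroups in the finite-dimensional space $\Gamma/\Gamma_k$ have a smallest member. So we can choose an adapted basis, with values $\xi_1,\dots,\xi_d$, such that $f(\xi_d)\neq0$ and every nonzero convex subgroup meets $\xi_d+\Gamma_k$. Put $\Gamma_0=\Gamma_k+\Q\xi_2+\dots+\Q\xi_d$. The image under $f$ of any nonempty open interval of $\Gamma_0$ is dense in $\Q_\ell$. Indeed, one may add to a point of the interval all sufficiently small rational multiples of a suitable element of $\xi_d+\Gamma_k$.

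Hence there are $\gamma_i\in\Gamma_0$ that converge to the cut of $\xi_1$ in $\Gamma_0$, with $f(\gamma_i)\to f(\xi_1)$. Consider the monomial valuations of $F_0$ that extend $v|_k$ and have values $\gamma_i,\xi_2,\dots,\xi_d$. They converge to $v|_{F_0}$. Extend them to valuations $v_i\to v$ of $F$, which are Abhyankar with $\tau(v_i)=1$. For almost all $i$ the character $Nf\circ v_i$ takes values in $\Zl$, and it is valuative for $F'$ by the first case. These characters converge to $Nf$, by the argument given above for a shared adapted basis. This proves the claim.

Return to the original flag $v$. By Lemma \ref{Local}(ii), $I_v^0\subset I^0_{v'}$ for some valuation $v'$ of $F'$, and $r(v')\geq d$. By symmetry the transcendence degrees agree. So $v'$ is a flag, and the two saturated modules are equal.
\end{proof}

\begin{lemm}\label{Reduced}
Let $w$ be a reduced curve valuation of $F$. There is a reduced curve valuation $w'$ of $F'$ with $I^0_{w'}=I^0_w$, $I_{w'}=I_w$ and $D_{w'}=D_w$. In particular $G_{Fw}=G_{F'w'}$. If $kw$ is locally finite, so is $k'w'$.
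\end{lemm}

\begin{proof}
By Lemma \ref{Flags}, $I=I^0_w$ is valuative for $F'$. Let $w'=v_I$. Every flag whose group contains $I$ refines $w'$, and there are infinitely many such groups. So $w'$ is Abhyankar and is not a flag. As $r(w')\geq d-1$, it is a reduced curve valuation with $I^0_{w'}=I$. Both $D_w$ and $D_{w'}$ are the centralizer of $I$, and both $I_w$ and $I_{w'}$ are its centre.

Let $kw$ be locally finite. Then the flags refining $w$ are its points. Suppose that $k'w'$ has a nontrivial valuation $u$, say $u(c)>0$, and let $z\in F'w'$ be nonconstant. For $n\geq1$, extend $u$ to $k'w'(z)$ by giving $z$ the value $n\,u(c)+\eta$, with $\eta>0$ infinitesimal, and extend it further to $F'w'$. Let $\chi_n$ be $[F'w':k'w'(z)]!$ times the coefficient of $\eta$. The characters $\chi_n$ take the same nonzero value at $z$. They are pairwise non-proportional, as one sees on the elements $z-c^m$. Each comes from a flag refining $w'$, so it is a $\Zl$-multiple of some $\ord_{P_n}$ with $P_n\in C_w$. The $P_n$ are distinct, hence $\chi_n\to0$, a contradiction.
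\end{proof}

\subsection{Detecting constant reductions}
For curve valuations $w$ of $F$ and $w'$ of $F'$, write $w\rightsquigarrow w'$ if the flag group of each point $w_P$ of $w$ is the flag group of a point $w'_{P'}$ of $w'$. This determines $w'$ and $P'$, and implies $I^0_w=I^0_{w'}$.

\begin{lemm}\label{Limit}
Let $w=\lim w_i$, where $w$ and the $w_i$ are curve valuations sharing an adapted basis, and suppose $w_i\rightsquigarrow w'_i$. Then $w'=\lim w_i'$ is a curve valuation and $w\rightsquigarrow w'$. If points $(w_i)_{P_i}$ converge to $w_P$, then the $(w'_i)_{P'_i}$ converge to $w'_{P'}$.
\end{lemm}

\begin{proof}
Let $x_1,\dots,x_{d-1},z$ be the basis and let $P\in C_w$. Choose a $w$-unit $t$ whose residue has $P$ as its only zero. Consider the elements of $Fw$ whose lifts have constant residue at almost all $w_i$. They form a relatively algebraically closed subfield that contains $kw$ but not the residue of $z$. So $t$ has nonconstant residue at almost all $w_i$. Points $(w_i)_{P_i}$ converge to $w_P$ exactly when almost all $P_i$ are zeros of $t$. In particular such families exist, and $x_1,\dots,x_{d-1},t$ is then an adapted basis for all these flags.

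Put $v'_P=\lim (w'_i)_{P'_i}$. Approximating characters gives $I^0_{w_P}\subset I^0_{v'_P}$ and $I^0_w\subset I^0_{w'}$. Thus the $v'_P$ are flags with pairwise distinct groups, and $r(w')\geq d-1$. They refine $w'$ and agree with it on $k'$. This forces $\tau(w')\geq1$. So $w'$ is a curve valuation and the $v'_P$ are points of it.
\end{proof}

\begin{prop}\label{Curves}
The relation $\rightsquigarrow$ is a bijection between the curve valuations of $F$ and those of $F'$, and $P\mapsto P'$ is a bijection between their points. Moreover:
\begin{itemize}
\item[(i)] if $kw$ is locally finite, then $D^0_w\subset D_{w'}$;
\item[(ii)] if $w$ is reduced, then $w'$ is the valuation of Lemma \ref{Reduced}.
\end{itemize}
\end{prop}

\begin{proof}
We show in three steps that every $w$ satisfies $w\rightsquigarrow w'$ for some $w'$.

\emph{Step 1: $kw$ is locally finite and $w$ is reduced.} Take $w'$ as in Lemma \ref{Reduced}. On both sides the flags refining the curve valuation are its points, so $w\rightsquigarrow w'$ by Lemma \ref{Flags}.

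\emph{Step 2: $kw$ is locally finite.} Let $x_1,\dots,x_{d-1},z$ be an adapted basis, and let $\Gamma_0$ be the rational span of $wk$ and $w(x_2),\dots,w(x_{d-1})$. It is nonzero because $k$ is not locally finite. Choose $\gamma_i\in\Gamma_0$ converging to the cut of $w(x_1)$. Modify $w|_{F_0}$ by giving $x_1$ the value $\gamma_i+\eta$, with $\eta>0$ infinitesimal. These valuations converge to $w|_{F_0}$, so they extend to curve valuations $w_i\to w$. The $w_i$ share the adapted basis, agree with $w$ on $k$, and are reduced. Step 1 and Lemma \ref{Limit} give $w'=\lim w'_i$.

We prove (i) at the same time. The fields $Fw$ and $Fw_i$ are extensions of $kw(\bar z)$ of degree at most $[F:F_0]$. So the embedding of $Fw$ in the ultraproduct of the $Fw_i$ comes from embeddings $Fw\to Fw_i$ of bounded degree. Given $f\in D^0_w$, compose its image in $G_{Fw}$ with the norms from the $Fw_i$. By $(*)$, this exhibits a nonzero multiple of $f$ as a limit of elements of $D_{w_i}=D_{w'_i}$. Hence $f\in D_{w'}$.

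\emph{Step 3: the general case.} Every finitely generated subring of $kw$ has a finite residue field, and the quotient map extends to a place of $kw$ with locally finite residue field. So there are such places converging to the trivial valuation. Extend them to $kw(\bar z)$ as Gauss valuations, then to $Fw$, and compose with $w$. We obtain curve valuations as in Step 2 that converge to $w$ and share its adapted basis. Lemma \ref{Limit} applies.

By symmetry, $w\rightsquigarrow w'\rightsquigarrow w''$ for some $w''$. Since $w$ and $w''$ have a point in common, they are equal. This gives the two bijections.

For (ii), let $w'_0$ be the valuation of Lemma \ref{Reduced}. As $I^0_{w'}=I^0_{w'_0}$, the valuation $w'$ refines $w'_0$ and induces a valuation $u$ of $F'w'_0$. Work in $G_{Fw}=G_{F'w'_0}$. The characters $\ord_Q$ with $Q\in C_{w'_0}$ come from flag groups, so they are trivial on $k_w^\times$ and lie in $H_{C_w}$. The submodule $A_{C_w}$ comes from the points of $w'$, so it kills $1+\m_u$. If $u$ were nontrivial, the $\ord_Q$ would be linearly independent on $1+\m_u$, by approximation. This contradicts the finite generation of $H_{C_w}/A_{C_w}$.
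\end{proof}

\subsection{Genus and degrees}
Let $w$ be reduced. In $G_{Fw}=G_{F'w'}$, the characters $\ord_P$ and $\ord_{P'}$ are primitive and proportional. So they differ by an element of $\Zl^\times$.

\begin{prop}\label{Genus}
Let $w$ be a reduced curve valuation with $kw$ not locally finite. Put $C=C_w$ and $C'=C_{w'}$.
\begin{itemize}
\item[(i)] For every closed point $P\in C$, we have $\deg P=\deg P'$.
\item[(ii)] If $k_w=kw$ and $k'w'$ has characteristic $\neq\ell$, then $g(C')\leq g(C)$.
\end{itemize}
\end{prop}

\begin{proof}
By Lemma \ref{Reduced}, $k'w'$ is not locally finite. Fix $P'$. Over every sufficiently large finitely generated subring of $k'_{w'}$, the curve $C'$ has a smooth model on which $P'$ is finite \'etale. In case (ii) the same holds for the $\ell$-torsion of its Jacobian. Such a ring is infinite, so by Chebotarev's theorem \cite{S65} it has a maximal ideal at which these finite \'etale schemes split completely. Extend these ideals to places of $k'_{w'}$ with locally finite residue fields. The special fibres $C'_i$ define valuations $u'_i$ of $F'w'$. Their composites $w'_i$ with $w'$ are curve valuations that converge to $w'$ and share an adapted basis with it.

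The corresponding valuations $w_i$ of $F$ have $I^0_{w_i}=I^0_w$, so they refine $w$ and induce valuations $u_i$ of $Fw$. By Lemma \ref{Limit}, the $u_i$ converge to the trivial valuation. The point $P'$ specializes to $\deg P'$ distinct points of $C'_i$. These give $\deg P'$ disjoint families of points of the $w'_i$ converging to $w'_{P'}$. Hence there are as many disjoint families of points of the $w_i$ converging to $w_P$.

Let $t\in Fw$ have $P$ as its only zero. For almost all $i$, it is a $u_i$-unit whose residue vanishes at these points, so this residue is nonconstant. Spread out $C$, $P$ and the finite map $t:C\to\PP^1$ over a finitely generated subring of $k_w$, with smooth geometrically connected fibres. This ring is contained in almost all the valuation rings of the $u_i$. Now $u_i$ extends a Gauss valuation of $k_w(t)$. By the fundamental inequality, the only such extension is the one defined by the special fibre $C_i$. So $u_i$ is a good reduction of $C$, and our points lie in the specialization of $P$. Therefore $\deg P'\leq\deg P$, and (i) follows by symmetry.

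For (ii), fix one such $i$. A good reduction has the same value group as its restriction to the constants. So $H_{C_i}$ is the saturated submodule of $G_{Fw}$ formed by the characters that kill the constants and $1+\m_{u_i}$. The same description holds for $H_{C'_i}$. By $(*)$, every element of $H_{C'_i}$ has a nonzero multiple that lifts to $D^0_{w'_i}$. Proposition \ref{Curves}(i), applied to $w'_i$, and the equality $k_w=kw$ then give $H_{C'_i}\subset H_{C_i}$. The bijection between points gives $A_{C'_i}=A_{C_i}$. Since $H_{C'_i}$ is saturated, \eqref{Pic} yields
$$2g(C')=\dim\Pic(C'_i)[\ell]\leq\dim\Pic(C_i)[\ell]\leq2g(C).\qedhere$$
\end{proof}

\subsection{Reconstructing function fields from Galois groups}
We deduce Corollary \ref{Galois} from Theorem \ref{Main}. If $\mu_\ell\subset F$, the multiplicative group of the maximal pro-$\ell$ extension of $F$ is $\ell$-divisible. So $\wh F=H^1(\Gamma_F,\Zl(1))$, with $\wh k$ inflated from $\Gamma_k$. For the same reason $H^2(\Gamma_F,\mu_{\ell^m}^{\otimes2})$ injects into $H^2(F,\mu_{\ell^m}^{\otimes2})$, which is $K^M_2(F)/\ell^m$ by \cite{MS}. Thus the isomorphism in (i) induces a compatible $\phi$.

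In case (ii), $\wh F=\Hom(\Gamma_F^c,\Zl(1))$. The cup product of two characters modulo $\ell^m$ vanishes exactly when the pair lifts to the Heisenberg group over $\Z/\ell^m$. This group has class two, so the condition can be read on $\Gamma_F^c$. Again we obtain a compatible $\phi$.

\section{Proof of Theorem \ref{Main}}\label{Proof}

\subsection{Notation}
Fix a normal projective model $X\subset\PP^n_k$ of $F$. The \emph{support} of $h\in\wh F$ is the set of prime divisors $Z$ of $X$ with $v_Z(h)\neq0$. If $v_Z(h)=0$, then $h$ has a restriction $h|_Z\in\wh{k(Z)}$. For a finite set $S$, let $\wh F_S$ be the module of classes supported in $S$. The $\ell$-torsion of the class group of $X_{\bar k}$ is finite, so $\wh F_S/\wh k$ is free of finite rank. For $y\in F'\setminus k'$ and $a\in k'$, put
$$g_{y,a}=\phi[y-a].$$
For fixed $y$, these classes are linearly independent modulo $\wh k$. So only finitely many of them are supported in a given finite set.

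\subsection{Bounding supports}\label{Bound}

\begin{prop}\label{Support}
For fixed $y$, the supports of the $g_{y,a}$ are finite, and their total degrees are bounded independently of $a$.
\end{prop}

\begin{proof}
Consider the curves $C$ cut out on $X$ by linear subspaces of codimension $d-1$ defined over $k$. Choose an ultrafilter on them that contains every dense open subset of the Grassmannian. This is possible since $k$ is infinite. By Bertini's theorem, almost all $C$ are smooth and geometrically connected, lie in the smooth locus of $X$, and have a fixed genus $g$. A regular system of parameters along $C$ defines a reduced curve valuation $w=w(C)$, trivial on $k$, with $C_w=C$. Let $w'=w'(C)$ correspond to it, and put $C'=C_{w'}$.

Let $h\in\wh F$ and $m\geq1$. Represent $h$ modulo $\ell^m$ by a rational function. Almost all $C$ meet the divisor of this function transversally. For such $C$ and any lift $\chi_P\in D_w$ of $\ord_P$, we have
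\begin{equation}\label{Test}
\chi_P(h)\equiv v_Z(h)\pmod{\ell^m}\quad\text{if $P$ lies on a component $Z$ of that divisor,}
\end{equation}
and $\chi_P(h)\equiv0$ otherwise.

We claim that $u=\lim w'(C)$ is trivial. An element $x\in1+\m_u$ is killed by $D_{w'}=D_w$ for almost all $C$. So $\phi[x]$ has empty support, by \eqref{Test}. Hence the image of $1+\m_u$ in $\wh{F'}/\wh{k'}$ spans a module of finite rank. By approximation at infinitely many prime divisors of $F'$, this forces $u$ to be trivial. Thus any given element of $F'^\times$ is a $w'$-unit for almost all $C$. This applies to the element $\ell$, so Proposition \ref{Genus} gives $g(C')\leq g$.

Write a bar for residues at $w'$. Proposition \ref{Genus}(i) and \eqref{Test} show the following, for given $a$ and $m$ and almost all $C$. The total degree of the divisors $Z$ with $v_Z(g_{y,a})\not\equiv0\pmod{\ell^m}$ equals the number of geometric points of $C'$ at which the order of $\bar y-\bar a$ is not divisible by $\ell^m$.

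Fix five distinct $a_1,\dots,a_5\in k'$, and let $B$ bound this degree for each of them when $m=1$. Let $e$ be the separable degree of $\bar y:C'\to\PP^1$, with $e=0$ if $\bar y$ is constant. For almost all $C$ the $\bar a_j$ are distinct. In the fibre over $\bar a_j$, all but at most $B$ points have multiplicity divisible by $\ell$. So this fibre has at most $B+e/2$ points. If $e>0$, the Hurwitz formula for the separable part of $\bar y$ gives
$$2g-2\geq-2e+5(e/2-B).$$
Hence $e\leq4g+10B$ for almost all $C$. For any $a$, the function $\bar y-\bar a$ has at most $2e$ geometric zeros and poles. So the total degree considered above is at most $8g+20B$ for all $a$ and $m$.
\end{proof}

\subsection{Recovering fibrations}
Suppose that $y_1,y_2\in F'^\times$ are distinct, and that $Z$ lies in the support of $\phi[y_1-y_2]$ but not in that of $\phi[y_1]$ or $\phi[y_2]$. The tame symbol at $Z$ of the image of the Steinberg relation $\{(y_1-y_2)/y_1,\ y_2/y_1\}=0$ gives
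\begin{equation}\label{Subst}
v_Z(\phi[y_1-y_2])\cdot\bigl(\phi[y_1]|_Z-\phi[y_2]|_Z\bigr)=0.
\end{equation}

In this subsection and the next we work with $L=F\bar k$ and $X_{\bar k}$. By Hilbert's Theorem 90, $\wh F/\wh k$ embeds in $\wh L$, and this remains true modulo $\ell$. We keep the notation $g_{y,a}$ for the images. The groups $\wh{\bar k(Z)}$ are torsion-free, so \eqref{Subst} becomes $\phi[y_1]|_Z=\phi[y_2]|_Z$.

A \emph{pencil} is a subfield $E\subset L$ of transcendence degree one over $\bar k$ that is algebraically closed in $L$. The submodule $\wh E\subset\wh L$ is saturated. A prime divisor $Z$ is \emph{horizontal} for $E$ if $v_Z$ is trivial on $E$, and \emph{vertical} otherwise. If $Z$ is horizontal, restriction to $Z$ is injective on $\wh E$. Only finitely many prime divisors are vertical for two distinct pencils $E$ and $E_1$. Hence $\wh E\cap\wh{E_1}$ has finite rank.

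\begin{lemm}\label{Pencil}
For each $y\in F'\setminus k'$ there is a unique pencil $E_y$ such that $g_{y,a}\in\wh{E_y}$ for all $a$.
\end{lemm}

\begin{proof}
Let $\mathcal Z$ be the union of the supports of the $g_{y,a}$. It is infinite. Fix $b\in k'$. Apply \eqref{Subst} to $(y-b)-(a-b)=y-a$. It shows that $g_{y,b}|_Z=0$ for all but finitely many $Z\in\mathcal Z$.

By Proposition \ref{Support}, $g_{y,b}\in H^1(U,\Zl(1))$ for some smooth dense open subset $U$. After shrinking $U$, there is a finite \'etale cover $U_1\to U$ such that $U_1$ has a smooth projective compactification \cite{dJ}. The map from $U_1$ to its generalized Albanese variety $\mathcal A$, a semi-abelian variety, is an isomorphism on $H^1(-,\Q_\ell)$; see \cite{S59,SS}. Summing this map over the fibres of the cover gives a morphism $\alpha:U\to\mathcal A$. There is then a class $h\in H^1(\mathcal A,\Zl(1))=\Hom(T_\ell\mathcal A,\Zl(1))$ such that $\alpha^*h$ is a nonzero multiple of $g_{y,b}$.

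Suppose that $Z$ meets $U$ and $g_{y,b}|_Z=0$. Let $\mathcal A_Z$ be the connected subgroup generated by the differences of points of $\alpha(Z\cap U)$. A suitable power of $Z\cap U$ dominates $\mathcal A_Z$ by a sum of differences, so $h$ vanishes on $T_\ell\mathcal A_Z$. Hence $h$ comes from the quotient of $\mathcal A$ by the sum of all the $\mathcal A_Z$. The map from $U$ to this quotient is nonconstant, since $g_{y,b}\neq0$. It contracts infinitely many divisors to points, so its image is a curve.

We obtain a pencil $E$ with $g_{y,b}\in\wh E$, for which all but finitely many $Z\in\mathcal Z$ are vertical. The last property shows that $E$ does not depend on $b$. Uniqueness holds because the $g_{y,a}$ span a module of infinite rank.
\end{proof}

Not all the $E_y$ are equal, because $\phi$ is surjective and $d\geq2$. For $\gamma\in\PGL_2(k')$, the class $g_{\gamma y,\gamma a}-g_{y,a}$ does not depend on $a$, whenever it is defined. In particular $E_{\gamma y}=E_y$.

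\subsection{Constructing a field embedding}

\begin{defi}\label{System}
A \emph{system} on a smooth projective curve $B/\bar k$ is a family $(d_a)_{a\in k'}$ of divisors with coefficients in $\Zl$ such that:
\begin{itemize}
\item[(a)] their supports are finite, of bounded cardinality;
\item[(b)] all but finitely many points of $B$ lie in at most one support;
\item[(c)] only finitely many $d_a$ are supported in any given finite set.
\end{itemize}
Consider curves whose function fields lie in a fixed algebraic closure $\Omega$ of $\bar k(B)$. Two systems on such curves are \emph{equivalent} if their pull-backs to a common cover agree outside a finite set of points that does not depend on $a$.
\end{defi}

Changing finitely many terms does not change the equivalence class. So $\PGL_2(k')$ acts on classes by relabelling. The group $\Aut(\Omega/\bar k)$ also acts on them. Let $B_y$ be the curve with function field $E_y$, let $\Omega_y$ be an algebraic closure of $E_y$, and let $d^y_a$ be the divisor of $g_{y,a}$ on $B_y$.

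\begin{lemm}\label{Compare}
\begin{itemize}
\item[(i)] If $E_y\neq E_z$, then $s=y-z$ is nonconstant and $E_s$ differs from $E_y$ and $E_z$.
\item[(ii)] Each family $(d^y_a)$ is a system.
\item[(iii)] For all $y,z\in F'\setminus k'$, some $\bar k$-isomorphism $\Omega_y\to\Omega_z$ carries the class of $(d^y_a)$ to the class of $(d^z_a)$.
\end{itemize}
\end{lemm}

\begin{proof}
Let $E_y\neq E_z$. Then $s\notin k'$, since $E_{z+c}=E_z$ for $c\in k'$. Suppose that $Z$ lies in the support of $g_{z,b}$ and is horizontal for $E_y$ and $E_s$. By \eqref{Subst},
\begin{equation}\label{Shift}
g_{y,a+b}|_Z=g_{s,a}|_Z\qquad\text{for all }a.
\end{equation}
If $E_s=E_y$, such a $Z$ exists for all but finitely many $b$. Then $g_{y,a+b}=g_{s,a}$ for all these $b$, contradicting linear independence. Exchanging $y$ and $z$ completes the proof of (i).

Conditions (a) and (c) hold by Proposition \ref{Support} and linear independence. Given $z$, choose $y$ with $E_y\neq E_z$. By (i), all but finitely many points of $B_z$ lie under a prime divisor $Z$ that is horizontal for $E_y$ and $E_s$. By \eqref{Shift}, such a $Z$ lies in the support of at most one $g_{z,b}$. This proves (b) for $z$, hence (ii).

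For (iii) we may assume $E_y\neq E_z$, by passing through a third element. For all but finitely many $c$, the support of $g_{s,c}$ contains a divisor $Z$ that is horizontal for $E_y$ and $E_z$. By \eqref{Subst},
\begin{equation}\label{Corr}
g_{y,a+c}|_Z=g_{z,a}|_Z\qquad\text{for all }a.
\end{equation}
These classes span a module of infinite rank. So $E_y$ and $E_z$ have the same algebraic closure in $\bar k(Z)$. We get an isomorphism $\theta_c:\Omega_y\to\Omega_z$ carrying the class of $(d^y_{a+c})$ to that of $(d^z_a)$. For suitable $c_1,c_2$, the map $\theta_{c_1}\theta_{c_1+c_2}^{-1}\theta_{c_2}$ is defined and has the required property.
\end{proof}

Fix $y_0\in F'\setminus k'$. Lemma \ref{Compare}(iii), applied to $y_0$ and $\gamma y_0$, shows that the system of $y_0$ satisfies the hypothesis of Lemma \ref{Rigidity} below. That lemma gives an embedding $\sigma:k'\to\bar k$, a nonzero $\epsilon\in\Zl$, and an element $t\in\Omega_{y_0}$. For each $y$, transport $t$ to $\tilde y\in\Omega_y$ by Lemma \ref{Compare}(iii). The group $\Aut(\Omega_y/E_y)$ fixes the class of $(d^y_a)$, hence it fixes $\tilde y$. So $\tilde y$ is a nonconstant element of $E_y^i$, and
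\begin{equation}\label{P}
\text{the classes }g_{y,a}-\epsilon[\tilde y-\sigma(a)],\ a\in k',\text{ are supported in a single finite set.}
\end{equation}
The $g_{y,a}$ take infinitely many values modulo $\ell$, so $\epsilon$ is a unit. We will use the following remark. Let $x,x_1$ be nonconstant functions on a variety. If for all $a$ the functions $x-\sigma(a)$ and $x_1-\sigma(a)$ have the same zeros outside a fixed finite set of divisors, then $x=x_1$. Indeed, $x-x_1$ vanishes on infinitely many divisors.

Define $\iota:F'\to L^i$ by $\iota(y)=\tilde y$ for $y\notin k'$, and $\iota=\sigma$ on $k'$.

\begin{lemm}
The map $\iota$ is a field embedding.
\end{lemm}

\begin{proof}
By the remark, \eqref{P} determines $\tilde y$. Hence $\iota(\gamma y)=\sigma(\gamma)\iota(y)$ for $\gamma\in\PGL_2(k')$. In particular $\iota$ commutes with inversion, with change of sign and with the addition of constants.

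Let $E_y\neq E_z$ and $s=y-z$. By \eqref{P}, for all but finitely many $c$ the divisor $Z$ in \eqref{Corr} can be chosen so that $\tilde s=\sigma(c)$ on $Z$. By \eqref{Corr}, \eqref{P} and the remark, $\tilde y-\sigma(c)=\tilde z$ on $Z$. So $\tilde y-\tilde z-\tilde s$ vanishes on infinitely many divisors. Thus $\iota$ is additive on pairs with distinct pencils.

If $E_y=E_z$, choose $x$ with $E_x\neq E_y$. By Lemma \ref{Compare}(i), $E_{z+x}\neq E_y$, and $y+z$ is either constant or has pencil $E_y$. Therefore
$$\iota(y)+\iota(z)+\iota(x)=\iota(y+z+x)=\iota(y+z)+\iota(x).$$
So $\iota$ is additive. An additive map between fields that preserves $1$ and inverses is multiplicative, by Hua's theorem \cite[Thm.~1.15]{Artin}.
\end{proof}

\subsection{End of the proof of Theorem \ref{Main}}

\subsubsection{Uniqueness}\label{Unique}
Let $\iota_1$ be another embedding that takes constants to constants and nonconstants to nonconstants, and satisfies \eqref{P} with a unit $\epsilon_1$. Let $\sigma_1$ be its restriction to $k'$. For fixed $y$ and all but finitely many $a$, the fibres $\iota(y)=\sigma(a)$ and $\iota_1(y)=\sigma_1(a)$ coincide. So the image of $(\iota(y),\iota_1(y))$ in $\PP^1\times\PP^1$ is a curve that projects bijectively to both factors. Hence
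$$\iota_1(y)=M(\iota(y)^q),\qquad \sigma_1(a)=M(\sigma(a)^q),$$
where $M\in\PGL_2(\bar k)$ and $q$ is an integral power of $p$ (with $q=1$ if $p=0$). Since $\sigma_1$ and $\sigma^q$ are field embeddings, $M$ is additive and multiplicative, so it is the identity. The equality $\sigma_1=\sigma^q$ shows that $q$ does not depend on $y$. Thus $\iota_1=\iota^q$ and $q\epsilon_1=\epsilon$.

This proves the injectivity in Theorem \ref{Main}. It also applies to the conjugates of $\iota$ under $\mathrm{Gal}(\bar k/k)$, for which $\epsilon_1=\epsilon$. So $\iota$ takes values in $F^i$, and $\sigma(k')\subset k$.

\subsubsection{The equality $\phi=\epsilon\iota_*$}
Put $\delta=\phi-\epsilon\iota_*:\wh{F'}\to\wh F$. We now work over $k$. We have $\delta(\wh{k'})\subset\wh k$. By \eqref{P}, for each $y$ the classes $\delta[y-a]$ are supported in a single finite set. We need a form of Bertini's theorem.

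\begin{lemm}\label{Bertini}
Let $x_1,x_2\in F$ be algebraically independent over $k$, and let $S$ be a finite set of prime divisors. For all but finitely many $\mu\in k$, and then all but finitely many $c\in k$, the function $x_1-\mu x_2-c$ vanishes to order prime to $\ell$ along a prime divisor $Z\notin S$ such that restriction $\wh F_S\to\wh{k(Z)}$ is injective.
\end{lemm}

\begin{proof}
Let $L_1/L$ be the finite Kummer extension defined by the image of $\wh F_S$ in $L^\times/\ell$. Put $s_\mu=x_1-\mu x_2$, and let $M_\mu$ be the separable algebraic closure of $\bar k(s_\mu)$ in $L_1$. The fields $M_\mu(x_1,x_2)$ lie in a finite separable extension of $\bar k(x_1,x_2)$, so there are only finitely many of them. If $\mu\neq\nu$ give the same field, then $M_\nu\subset M_\mu(s_\nu)$. The latter is regular over $\bar k(s_\nu)$, so $M_\nu=\bar k(s_\nu)$.

Thus $M_\mu=\bar k(s_\mu)$ for all but finitely many $\mu$. For such $\mu$, the general fibre of $s_\mu$ is irreducible on $X_{\bar k}$ and on its normalization in $L_1$, and its multiplicity is $1$ or a power of $p$. Let $Z$ be the fibre over a general $c\in k$. It is geometrically integral, so $\wh k$ injects into $\wh{k(Z)}$. It is inert in $L_1$, so the map $\wh F_S/\wh k\to\wh{\bar k(Z)}$ is injective modulo $\ell$. Since the source is free of finite rank and the target is torsion-free, this map is injective.
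\end{proof}

Let $z\in F'\setminus k'$, and choose $y$ with $E_y\neq E_z$. After a finite purely inseparable extension of $F$, we may assume $\iota(y),\iota(z)\in F$. Choose $S$ such that $\wh F_S$ contains $\delta[z]$ and all the $\delta[y-a]$. Then it contains all the $\delta[\lambda y+c]$ with $\lambda\neq0$.

Apply Lemma \ref{Bertini} to $\iota(z)$ and $\iota(y)$. For all but finitely many $\lambda\in k'$, and then all but finitely many $c\in k'$, we get a divisor $Z$ on which $\iota(z)=\iota(\lambda y+c)$. By \eqref{P} for $z-\lambda y$, the number $v_Z(\phi[z-\lambda y-c])$ is a unit, again for all but finitely many $c$. We may also assume that $Z$ is horizontal for $E_y$ and $E_z$. Then \eqref{Subst} gives $\phi[z]|_Z=\phi[\lambda y+c]|_Z$, and the same equality holds for $\iota_*$. By the injectivity of restriction,
$$\delta[z]=\delta[\lambda y+c].$$
The element $z^2$ has the same pencil as $z$. So the argument applies to it with the same $y$, and we can choose $\lambda$ and $c$ to work for both. Hence $\delta[z^2]=\delta[z]$, that is, $\delta[z]=0$. Nonconstant elements generate $F'^\times$, so $\delta=0$.

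\subsubsection{Conclusion}
We have shown that $\phi=\epsilon\iota_*$. In the same way $\phi^{-1}=\epsilon'\iota'_*$ for an embedding $\iota':F\to F'^i$. Extend both embeddings to the perfect closures. Their composite $\iota\iota'$ acts on $\wh F$ by a scalar, so it is a power of Frobenius by \ref{Unique}. Hence $\iota$ maps $F'^i$ onto $F^i$ and $k'$ onto $k$. This proves Theorem \ref{Main}.\qed

\section{Rigidity of systems of divisors on a curve}\label{Rigid}

We keep the notation of Definition \ref{System}, and recall that $k'$ is not locally finite.

\begin{lemm}\label{Rigidity}
Let $(d_a)$ be a system on $B$. Assume that for every $\gamma\in\PGL_2(k')$, some element of $\Aut(\Omega/\bar k)$ carries the class of $(d_{\gamma a})$ to the class of $(d_a)$. Then there are an element $t\in\Omega\setminus\bar k$, a field embedding $\sigma:k'\to\bar k$ and a nonzero $\epsilon\in\Zl$ such that $(d_a)$ is equivalent to $\bigl(\epsilon\dv(t-\sigma(a))\bigr)$. Every automorphism fixing the class of $(d_a)$ fixes $t$.
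\end{lemm}

\subsection{The smallest curve of definition}
Put $E=\bar k(B)$, and let $\Sigma\subset\Aut(\Omega/\bar k)$ be the stabilizer of the class of $(d_a)$. Suppose that $h_1,\dots,h_n\in\Sigma$ have distinct restrictions to $E$. They define distinct morphisms $\pi_j:B_1\to B$, where $B_1$ is the curve of the compositum of the $h_jE$. For $Q$ outside a finite subset of $B_1$, the points $\pi_j(Q)$ are distinct and lie in the same supports. By (c), the union of the supports is infinite. So $n$ is at most the bound in (a).

Thus $\Sigma$ induces only finitely many embeddings of $E$. It acts through a finite group on the compositum of their images. Let $M=\bar k(B_0)$ be the fixed field. Outside a finite set the pulled-back system is invariant, so it descends to $B_0$. Hence $\Sigma=\Aut(\Omega/M)$. We replace $(d_a)$ by an equivalent system on $B_0$ whose supports are pairwise disjoint.

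\subsection{The action of $\PGL_2(k')$}
The automorphism attached to $\gamma$ is unique modulo $\Sigma$ and normalizes $\Sigma$. So it induces a well-defined automorphism of $M^i$. When $p>0$, this automorphism maps $M$ onto $M^{p^n}$ for some $n\in\Z$, and $\gamma\mapsto n$ is a homomorphism. As $\PGL_2(k')$ has torsion abelianization, $n=0$. We obtain a homomorphism $\rho:\PGL_2(k')\to\Aut(B_0)$. Since the supports are disjoint, for each $\gamma$ we have
\begin{equation}\label{Equiv}
d_{\gamma a}=\rho(\gamma)_*d_a\qquad\text{for all but finitely many }a.
\end{equation}
By (c) and disjointness, $\rho$ is injective. The automorphism group of a curve of positive genus is virtually abelian, so $B_0\simeq\PP^1$.

The translations of $k'$ map to an infinite abelian subgroup of $\PGL_2(\bar k)$, on which the dilations act faithfully. Such a subgroup cannot lie in a torus, so it is unipotent. Choose a coordinate $t$ that is infinite at its fixed point. Then translation by $b$ acts as $t\mapsto t+\sigma(b)$, where $\sigma$ is additive, and we scale $t$ so that $\sigma(1)=1$. Dilation by $\lambda$ acts by an affine map, of slope $\chi(\lambda)$, say. Conjugation gives $\sigma(\lambda b)=\chi(\lambda)\sigma(b)$. So $\chi=\sigma$, and $\sigma$ is a field embedding. The dilations commute, so they have a common finite fixed point. We take it to be $t=0$, and we remove $0$ and $\infty$ from the supports.

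\subsection{End of the proof}
For $a\neq0$, let $e_a$ be the image of $d_a$ under $t\mapsto t/\sigma(a)$. By \eqref{Equiv}, for each $\lambda\in k'^\times$ we have $e_{\lambda a}=e_a$ for all but finitely many $a$. Since $k'$ is not locally finite, $k'^\times$ has a subgroup $\Lambda\simeq\Z^2$. The Cayley graph of $\Z^2$ has one end. So $a\mapsto e_a$ is constant outside a finite set on each coset of $\Lambda$, and it is constant on all but finitely many cosets. Comparing $\Lambda$ with $\lambda\Lambda$ shows that the constant is the same on all cosets. Hence there is a divisor $e$ with $e_a=e$ for all but finitely many $a$. It is nonzero by (c).

Let $x$ be a point in the support of $e$. Apply \eqref{Equiv} to translation by $1$. For some $x_1$ in the support of $e$ and infinitely many $a$, we get
$$\sigma(a)x+1=(\sigma(a)+1)x_1.$$
So $x=x_1=1$. Thus $e$ is a nonzero multiple $\epsilon$ of the point $1$. For all but finitely many $a$, the divisor $d_a$ is therefore $\epsilon$ times the point $\sigma(a)$. Finally $t\in M$ is fixed by $\Sigma$.\qed

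\end{document}
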